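\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[thm]
\newtheorem{conj}{Conjecture}
\newtheorem{dfn}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\ubf}{\mathbf{u}}
\newcommand{\wbf}{\mathbf{w}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\md}[1]{\;(\mathrm{mod}\;#1)}

\begin{document}

\title{A Counterexample to Artin's Conjecture for\\ Systems of Quadratic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every large $r$ there are $r$ quadratic forms in more than $4r$ variables with no non-trivial common zero over $\Q_2$. Thus Artin's conjecture is false for systems of quadratic forms. In particular, Meyer's theorem does not extend to smooth complete intersections of $r$ quadrics in $4r+1$ variables. The proof is an elementary construction modulo $4$, based on a linear relation between eighteen subsets of $(\Z/4\Z)^6$.
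\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{\emph{2020 Mathematics Subject Classification:} 11D88, 11E08, 11D72, 11D79}}

\tableofcontents

\section{Introduction}

How many variables are needed to ensure that $r$ quadratic forms over a field $K$ have a non-trivial common zero? We write $\beta(r;K)$ for the largest $n$ such that some system of $r$ quadratic forms in $n$ variables over $K$ vanishes only at the origin of $K^n$. It is classical that $\beta(1;\Q_p)=4$. Taking $r$ copies of an anisotropic quaternary form, in disjoint sets of variables, one sees that $\beta(r;\Q_p)\ge 4r$. Artin's conjecture on $p$-adic forms \cite[Preface]{Artin} predicts that nothing better is possible.

\begin{conj}\label{conj}
For every $r\ge1$ and every prime $p$ one has $\beta(r;\Q_p)=4r$.
\end{conj}

The corresponding statement for $\F_p((t))$ is a theorem of Lang \cite{Lang}. For forms of higher degree Artin's conjecture was disproved by Terjanian \cite{Ter}, who found a quartic counterexample over $\Q_2$. More recently Li has given three cubic forms in $28$ variables with no non-trivial $2$-adic zero; see Dietmann and Wooley \cite[\S\S1, 6.2]{DW}. The quadratic case has however remained open. It is posed by Heath-Brown as \cite[Question 4]{HBicm} and as \cite[Conjecture 1]{HBsurvey}.

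Previous results have all been in the positive direction. Demyanov \cite{Dem} proved Conjecture \ref{conj} for $r=2$, and the work of Birch and Lewis \cite{BL} and Schuur \cite{Schuur} covers $r=3$ when $p\ge 11$. The theorem of Ax and Kochen \cite{AK} handles all primes that are large in terms of $r$. Heath-Brown \cite{HBcomp} showed that
\begin{equation}\label{HB}
\beta(r;K)=4r\quad\mbox{for any $p$-adic field $K$ with residue field of size}\ \ge(2r)^r.
\end{equation}
For arbitrary $p$ one has the bound $\beta(r;\Q_p)\le 2r^2+2r$ of Leep \cite{Leep}, and refinements with the same leading term, for which see Martin \cite{Martin} and \cite{HBsurvey}. To our knowledge no lower bound exceeding $4r$ has been given for any $r$ or $p$.

The main purpose of this paper is to disprove Conjecture \ref{conj}.

\begin{thm}\label{thm1}
There is a positive integer $r<10^{15}$, and there are quadratic forms $Q_1,\ldots,Q_r\in\Z[x_1,\ldots,x_{4r+2}]$, such that the congruences
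\[Q_1(\x)\equiv\cdots\equiv Q_r(\x)\equiv0\md{4}\]
hold only when all the $x_i$ are even. In particular these forms have no non-trivial common zero over $\Q_2$.
\end{thm}

The forms are constructed explicitly, and the proof requires no machine computation. We expect that there are far smaller examples. Once a single example is available, the conjecture fails for every large $r$, and by an amount proportional to $r$.

\begin{thm}\label{thm2}
For every $r\ge1$ we have
\[\beta(r;\Q_2)\ge 4r+2\lfloor 10^{-15}r\rfloor,\]
and there are forms with integer coefficients which demonstrate this.
\end{thm}

Thus the hypothesis on the residue field in (\ref{HB}) cannot be removed. The analogue of Conjecture \ref{conj} for totally imaginary number fields also fails, as one sees by taking $K=\Q(\sqrt{-7})$ in the following immediate consequence.

\begin{cor}
If $K$ is a number field which embeds in $\Q_2$, then $\beta(r;K)>4r$ for all $r\ge10^{15}$.
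\end{cor}

We turn next to rational points. Meyer's theorem states that an indefinite rational quadratic form in five or more variables has a non-trivial rational zero. Kim and Yeon \cite[Theorem 1.2]{KY} have recently shown that a smooth complete intersection of $r$ quadrics over $\Q$, in $n\ge4r+1$ variables, has a rational point if it has a real point and a $p$-adic point for each $p\le(2r)^r$. They conjecture \cite[Conjecture 1.1]{KY} that, as in Meyer's theorem, the real point alone suffices. Our last result shows that the $2$-adic condition is necessary.

\begin{thm}\label{thm3}
Let $r\ge10^{15}$ and $4r+1\le n\le4r+2\lfloor10^{-15}r\rfloor$. Then there is a smooth complete intersection of $r$ quadrics in $\mathbb{P}^{n-1}$, defined over $\Q$, which has points over $\R$ and over $\Q_p$ for every odd prime $p$, but has no point over $\Q_2$.
\end{thm}

We should stress that our construction is special to the prime $2$. It does not decide Conjecture \ref{conj} for any odd $p$, nor for small values of $r$ such as $r=3$.

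\subsection{Method of proof}

Suppose we are given $a$ quadratic forms which are required to vanish modulo $2$, and $b$ which are required to vanish modulo $4$. A device used in Terjanian's example \cite{Ter} allows one to pack two copies of such a system into $a+2b$ congruences modulo $4$. It is therefore enough to find a system in more than $2a+4b$ variables whose solutions all have even coordinates. One may think of a congruence modulo $2$ as costing two variables, and of a congruence modulo $4$ as costing four.

We shall work with subsets of $(\Z/4\Z)^N$ defined by linear congruences modulo $2$ and quadratic congruences modulo $4$. We call these ``cells''. The weight of a cell is found by counting $1$ for each linear congruence and $4$ for each quadratic one. The argument then has three stages.

In Section \ref{sec_id} we express the indicator function of the even vectors in $(\Z/4\Z)^6$ as an integer combination of indicator functions of cells of weight at most $5$. Here the weight is smaller than the number of variables, and this saving of $1$ is the source of the counterexample. The relation exploits the carry in $1+1=2$. To bring this into play we use the nine points and six lines on the quadric $x_1x_4+x_2x_3=0$ over $\F_2$. This configuration, with its single inconsistent sign, is the ``magic square'' which Mermin \cite{Mermin} and Peres \cite{Peres} introduced in the study of hidden variables in quantum mechanics.

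In Section \ref{sec_part} we remove the signs and the overlaps, at the expense of adding variables. The outcome is a partition of the primitive vectors in $(\Z/4\Z)^{513}$ into cells of weight at most $512$. The idea that a cover with suitable multiplicities can be turned into a true partition of a larger product space is due to Gruslys, Leader and Tan \cite{GLTan} and Gruslys, Leader and Tomon \cite{GLTomon}. We need to keep exact track of the weights, and so give a direct argument.

In Section \ref{sec_cong} we convert the partition into congruences. To each cell we attach a vector of $512$ linear forms, in auxiliary variables, which is non-zero modulo $2$ precisely on that cell. This is done with norm forms, whose use as building blocks goes back to Artin and Lang \cite{Lang}. Each auxiliary congruence brings with it exactly as many new variables as it costs, so that the number of cells is immaterial. Since the cells are disjoint we may add the vectors together without any cancellation. Requiring the sum to vanish then excludes all primitive vectors in $513$ variables, at a cost of only $512$.

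\subsection{Notation}

We put $\V_N=(\Z/4\Z)^N$. A vector over $\Z$ or $\Z/4\Z$ is \emph{even} if all its coordinates are even, and \emph{primitive} otherwise. The indicator function of a set $A$ is denoted by $\one_A$. An \emph{integral} form is a homogeneous polynomial with integer coefficients; the cross terms of a quadratic form may have odd coefficients. Any integral quadratic form vanishes modulo $4$ at an even vector. By a \emph{quadratic congruence modulo $m$} we mean a congruence $Q\equiv0\md{m}$ in which $Q$ is an integral quadratic form.

We shall make frequent use of the forms
\[f(u,v)=u^2+uv+v^2,\qquad H(\ubf)=f(u_1,u_2)+2f(u_3,u_4).\]
The value $f(u,v)$ is odd unless $u$ and $v$ are both even, in which case it is divisible by $4$. Consequently
\begin{equation}\label{H}
H(\ubf)\equiv0\md{4}\quad\mbox{if and only if $\ubf$ is even.}
\end{equation}

\section{Cells}

A \emph{linear condition} on $\x\in\V_N$ is a congruence $\ell(\x)\equiv c\md{2}$, where $\ell$ is an integral linear form and $c\in\{0,1\}$. A \emph{quadratic condition} is a congruence $Q(\x)\equiv c\md{4}$, where $Q$ is an integral quadratic form and $c\in\Z$.

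\begin{dfn}
A subset of $\V_N$ is a ``cell of weight at most $w$'' if it is the solution set of $\lambda$ linear conditions and $\kappa$ quadratic conditions, with $\lambda+4\kappa\le w$. It is an ``anchored'' cell of weight at most $w$ if these conditions can be chosen so that one of the linear conditions has $c=1$.
\end{dfn}

The product of cells of weights at most $w$ and $w'$ is a cell of weight at most $w+w'$, and is anchored if either factor is. The anchor will be used in Section \ref{sec_cong} to make the conditions homogeneous.

Let $E$ be the set of even vectors in $\V_6$. We define the \emph{atoms} of $\V_6$ to be $E$ together with the pairs $\{\x,-\x\}$ for primitive $\x$. There are $1+(4^6-2^6)/2=2017$ atoms, and they partition $\V_6$.

\begin{lemma}\label{atoms}
Every cell in $\V_6$ is a union of atoms. Each atom is a cell of weight at most $26$, and is anchored unless it is $E$.
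\end{lemma}

The first statement holds because linear forms modulo $2$ and quadratic forms modulo $4$ are constant on atoms. The set $E$ is defined by six linear conditions. If $\x$ is primitive we choose $h$ with $x_h$ odd, and consider the conditions
\[z_i\equiv x_i\md{2}\quad(1\le i\le6),\qquad z_hz_i\equiv x_hx_i\md{4}\quad(i\ne h)\]
on $\z\in\V_6$. They are satisfied by $\pm\x$. Conversely they imply that $\z=(z_hx_h)\x=\pm\x$, since odd squares are $1$ modulo $4$. The weight is $6+4\cdot5=26$, and the condition that $z_h$ is odd provides an anchor.

\section{An identity in six variables}\label{sec_id}

The aim of this section is the following relation.

\begin{prop}\label{prop_id}
Put $C_0=E$. There are cells $C_1,\ldots,C_8$ and $D_0,\ldots,D_8$ in $\V_6$, each of weight at most $5$, such that
\begin{equation}\label{id}
\sum_{i=0}^8\one_{C_i}=\sum_{j=0}^8\one_{D_j}.
\end{equation}
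\end{prop}

Throughout the section we write $\xi=x_3+x_4+x_5+x_6$, and
\[W=\{\x\in\V_6:\ x_1,\ldots,x_4\mbox{ odd}\},\qquad U=\{\x\in\V_6:\ x_1,\ldots,x_6\mbox{ odd}\}.\]
Note that $\xi$ is even on $U$.

\subsection{Six pairs of cells}

For $1\le s\le6$ we define linear forms $\ell_s,m_s$ and a quadratic form $R_s$ as follows.
\[\begin{array}{c|c|c|c}
s&\ell_s&m_s&R_s\\ \hline
1&x_3&x_4&x_1x_4+x_2x_3\\
2&x_1&x_2&0\\
3&x_1+x_3&x_2+x_4&x_3x_4\\
4&x_2&x_4&x_1x_4\\
5&x_1&x_3&x_2x_3\\
6&x_1+x_2&x_3+x_4&x_1(x_3+x_4)
\end{array}\]
We then set
\begin{align*}
P_s&=\{\x\in\V_6:\ \ell_s\mbox{ even},\ R_s+x_5x_6\equiv0\md{4}\},\\
P'_s&=\{\x\in\V_6:\ \ell_s\mbox{ even},\ R_s+x_5x_6+m_s^2\equiv1\md{4}\}.
\end{align*}
These are cells of weight at most $5$. Let
\[F=\sum_{s=1}^3(\one_{P_s}-\one_{P'_s})-\sum_{s=4}^6(\one_{P_s}-\one_{P'_s}).\]

\begin{lemma}\label{lemF}
The function $F+\one_W$ vanishes outside $U$. On $U$ it takes the value $1$ when $\xi\equiv0\md{4}$, and the value $3$ when $\xi\equiv2\md{4}$.
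\end{lemma}

For the proof let $A_s$ be the set on which $\ell_s$ and $m_s$ are both even. Define $\phi$ on $\Z/4\Z$ by
\[\phi(0)=1,\qquad\phi(1)=-1,\qquad\phi(2)=\phi(3)=0.\]
When $m_s$ is odd the conditions defining $P_s$ and $P_s'$ are the same, while when $m_s$ is even we have $m_s^2\equiv0\md{4}$. Hence
\begin{equation}\label{diff}
\one_{P_s}-\one_{P'_s}=\one_{A_s}\,\phi(R_s+x_5x_6).
\end{equation}

Whether $\x$ lies in $A_s$ depends only on the parity class of $(x_1,x_2,x_3,x_4)$. Each $A_s$ consists of the class $0000$ and three others. In the table below, the three non-zero classes of $A_s$ appear in the row labelled $s$, for $s=1,2,3$. Those of $A_t$ appear in the column labelled $t$, for $t=4,5,6$. Beneath each class we record the form $R_s-R_t$.
\[\begin{array}{c|c|c|c}
&t=4&t=5&t=6\\ \hline
s=1&1000&0100&1100\\
&x_2x_3&x_1x_4&(x_2-x_1)x_3\\ \hline
s=2&0010&0001&0011\\
&-x_1x_4&-x_2x_3&-x_1(x_3+x_4)\\ \hline
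s=3&1010&0101&1111\\
&(x_3-x_1)x_4&x_3(x_4-x_2)&(x_3-x_1)(x_4-x_1)-x_1^2
\end{array}\]

On the class $0000$ all six forms $R_s$ vanish modulo $4$, so that the six terms (\ref{diff}) are equal and $F=0$. On a non-zero class that is absent from the table all six terms vanish. On a class in row $s$ and column $t$ we have
\[F=\phi(R_s+x_5x_6)-\phi(R_t+x_5x_6).\]
In eight of the nine positions the table exhibits $R_s-R_t$ as a product of two even factors, and again $F=0$. Thus $F$ vanishes outside $W$.

On $W$ the last entry of the table shows that $R_6\equiv R_3+1\md{4}$. Hence
\[F=\phi(T)-\phi(T+1),\qquad\mbox{where}\quad T=x_3x_4+x_5x_6.\]
For $T\equiv0,1,2,3\md{4}$ this gives $F+1=3,0,1,0$ respectively. On $W\setminus U$ the value of $T$ is odd, so that $F+1=0$. Finally, since $uv\equiv u+v-1\md{4}$ for odd $u$ and $v$, we have $T\equiv\xi-2\md{4}$ on $U$. This yields the values stated in Lemma \ref{lemF}.

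\subsection{A seventh pair}

We now remove the dependence on $\xi$. Write
\[f_1=f(x_1+x_2,\,x_2+x_3),\qquad f_2=f(x_3+x_4,\,x_4+x_5),\]
and define two more cells of weight at most $5$ by
\begin{align*}
P_7&=\{\x\in\V_6:\ \xi\mbox{ even},\ x_1\xi+f_1\equiv0\md{4}\},\\
P'_7&=\{\x\in\V_6:\ \xi\mbox{ even},\ x_1\xi+f_1+2f_2\equiv2\md{4}\}.
\end{align*}

\begin{lemma}\label{lemG}
The function $G=\one_{P_7}-\one_{P_7'}$ vanishes outside $E\cup U$, and is equal to $1$ on $E$. On $U$ it takes the value $1$ when $\xi\equiv0\md{4}$, and the value $-1$ when $\xi\equiv2\md{4}$.
\end{lemma}

If $\xi$ or $f_1$ is odd then $\x$ lies in neither cell. If $f_2$ is odd then the two sets of conditions are the same. So $G$ vanishes unless $\xi$, $f_1$ and $f_2$ are all even. In that case $x_1,\ldots,x_5$ have the same parity, and then so does $x_6$, whence $\x\in E\cup U$. On $E\cup U$ both $f_1$ and $f_2$ are divisible by $4$, so that $G$ is $1$ or $-1$ according as $x_1\xi\equiv0$ or $2\md{4}$. It remains only to note that $x_1\xi\equiv0\md{4}$ on $E$, and that $x_1\xi\equiv\xi\md{4}$ on $U$.

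\subsection{Proof of Proposition \ref{prop_id}}

Lemmas \ref{lemF} and \ref{lemG} together show that
\[F+G+\one_W=\one_E+2\cdot\one_U.\]
The set $L=E\cup U$ is defined by the five linear conditions $x_i+x_{i+1}\equiv0\md{2}$, and $W$ is defined by four linear conditions. Since $\one_U=\one_L-\one_E$ we obtain
\[\one_E+\one_W+\sum_{s\in\{1,2,3,7\}}\one_{P_s}+\sum_{s=4}^6\one_{P_s'}
=\one_L+\one_L+\sum_{s\in\{1,2,3,7\}}\one_{P'_s}+\sum_{s=4}^6\one_{P_s}.\]
There are nine sets on each side, and all but $E$ are cells of weight at most $5$. This is the required relation (\ref{id}).

It is instructive to see why no such relation exists over $\F_2[t]/(t^2)$. On the subspace $\F_2^6$ of constant vectors, a quadratic condition modulo $t^2$ amounts to two quadratic equations over $\F_2$. By the Chevalley--Warning theorem, a cell of weight at most $5$ would therefore contain an even number of constant vectors. However the analogue of $E$ contains exactly one.

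\section{A partition of the primitive vectors}\label{sec_part}

We next pass from the identity (\ref{id}) to a partition.

\begin{prop}\label{prop_part}
The set of primitive vectors in $\V_{513}$ is a disjoint union of fewer than $2\cdot10^{11}$ anchored cells of weight at most $512$.
\end{prop}

\subsection{A matching lemma}

By an \emph{edge} in $\F_2^{19}$ we mean a pair of vectors which differ in exactly one coordinate. Let $\epsilon_0,\ldots,\epsilon_{18}$ be the standard basis, and for $0\le i,j\le8$ put
\[u_i=\epsilon_0+\epsilon_i,\qquad p_{ij}=u_i+\epsilon_{9+j},\qquad q_{ij}=p_{ij}+\epsilon_{18},\qquad v_j=\epsilon_0+\epsilon_{9+j}+\epsilon_{18}.\]
After adding $\epsilon_0$ these become $\epsilon_i$, $\epsilon_i+\epsilon_{9+j}$, $\epsilon_i+\epsilon_{9+j}+\epsilon_{18}$ and $\epsilon_{9+j}+\epsilon_{18}$, so they are all distinct. We write $\Gamma$ for the set of these $180$ vectors. Each of them has at most four non-zero coordinates, and $u_0=0$.

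\begin{lemma}\label{match}
Let $I,J\subseteq\{0,\ldots,8\}$ with $\#I=\#J$. Then the set
\[\Gamma\setminus\big(\{u_i:i\in I\}\cup\{v_j:j\in J\}\big)\]
is a disjoint union of edges.
\end{lemma}

To see this, observe that $\{u_i,p_{ij}\}$, $\{p_{ij},q_{ij}\}$ and $\{q_{ij},v_j\}$ are all edges. Choose a bijection $\sigma$ from the complement of $I$ to the complement of $J$. When $i\notin I$ and $j=\sigma(i)$ we take the two edges $\{u_i,p_{ij}\}$ and $\{q_{ij},v_j\}$. For every other pair $(i,j)$ we take $\{p_{ij},q_{ij}\}$. Each of the required vectors then occurs exactly once.

\subsection{The additional variables}

We write $\V_{513}=\V_6\times\V_{507}$, and split each $\y\in\V_{507}$ into $19$ blocks $\y_0,\ldots,\y_{18}$. Thirteen of the blocks have length $27$ and six have length $26$. The \emph{pattern} of $\y$ is the vector in $\F_2^{19}$ whose $h$-th coordinate is $1$ if $\y_h$ is primitive, and $0$ if $\y_h$ is even. For $\omega\in\F_2^{19}$ let $Y(\omega)$ be the set of $\y$ with pattern $\omega$, and let $|\omega|$ be the number of non-zero coordinates of $\omega$. We write $Y^*$ for the union of the sets $Y(\omega)$ with $|\omega|\ge5$.

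\begin{lemma}\label{blocks}
The following statements hold.
\begin{enumerate}
\item[(i)] If $|\omega|\le4$ then $Y(\omega)$ is a disjoint union of at most $27^4$ cells of weight at most $507$. They are anchored if $\omega\ne0$.
\item[(ii)] If $\{\omega,\omega'\}$ is an edge contained in $\Gamma$, then $Y(\omega)\cup Y(\omega')$ is a disjoint union of at most $27^3$ cells of weight at most $481$. They are anchored if the edge does not contain $0$.
\item[(iii)] The set $Y^*$ is a disjoint union of at most $\binom{19}{5}27^5$ anchored cells of weight at most $507$.
\end{enumerate}
\end{lemma}

Consider a single block, of length $d$. Its even vectors form a cell of weight at most $d$. If its primitive vectors are classified by the position of the first odd coordinate, they fall into $d$ anchored cells of weight at most $d$. Taking products we obtain (i).

For (ii) we may suppose that $|\omega'|=|\omega|+1$, so that $|\omega|\le3$. The set $Y(\omega)\cup Y(\omega')$ imposes no condition on the block in which the two patterns differ, and this block has length at least $26$. We treat the other blocks as in (i), obtaining cells of weight at most $507-26$. They are anchored if $\omega\ne0$.

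For (iii) we classify $\y$ according to its first five primitive blocks, and the position of the first odd coordinate in each of them. Every class is defined by prescribing the parities of certain coordinates, some of which are to be odd, and so is a cell of the kind required.

\subsection{Proof of Proposition \ref{prop_part}}

Let $A$ be an atom of $\V_6$. By Lemma \ref{atoms}, each of the sets $C_i$ and $D_j$ either contains $A$ or is disjoint from it. It follows from (\ref{id}) that
\[I(A)=\{i:A\subseteq C_i\}\qquad\mbox{and}\qquad J(A)=\{j:A\subseteq D_j\}\]
have the same cardinality. Let $\mathcal{M}(A)$ be a collection of edges provided by Lemma \ref{match} for these two sets. It contains at most $90$ edges. We claim that the following sets partition $\V_6\times\V_{507}$:
\begin{enumerate}
\item[(a)] $\V_6\times Y^*$, and $\V_6\times Y(\omega)$ for each $\omega\notin\Gamma$ with $|\omega|\le4$;
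\item[(b)] $C_i\times Y(u_i)$ and $D_j\times Y(v_j)$, for $0\le i,j\le8$;
\item[(c)] $A\times\big(Y(\omega)\cup Y(\omega')\big)$, for each atom $A$ and each $\{\omega,\omega'\}\in\mathcal{M}(A)$.
\end{enumerate}

Indeed, take any $(\x,\y)$. Let $A$ be the atom containing $\x$, and let $\omega$ be the pattern of $\y$. If $\omega\notin\Gamma$ then $(\x,\y)$ lies in exactly one set of type (a), and in none of the other types. If $\omega=u_i$ with $i\in I(A)$, or $\omega=v_j$ with $j\in J(A)$, then it lies in exactly one set of type (b). It lies in no set of type (c), since no edge of $\mathcal{M}(A)$ contains $\omega$. For any other $\omega\in\Gamma$ the point lies in no set of type (a) or (b), and $\omega$ belongs to exactly one edge of $\mathcal{M}(A)$. The claim is therefore correct.

The set $C_0\times Y(u_0)=E\times Y(0)$ consists precisely of the even vectors of $\V_{513}$. We discard it, and subdivide the remaining sets by means of Lemma \ref{blocks}. Those of type (a) produce anchored cells of weight at most $507$, since $0\in\Gamma$. Those of type (b) produce anchored cells of weight at most $5+507=512$, since $u_1,\ldots,u_8$ and $v_0,\ldots,v_8$ are non-zero.

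By Lemma \ref{atoms}, the sets of type (c) produce cells of weight at most $26+481=507$. These are anchored if $A\ne E$. They are also anchored if $A=E$, because $0\in I(E)$, so that no edge of $\mathcal{M}(E)$ contains $u_0=0$.

Finally, there are $5036$ patterns with $|\omega|\le4$, and each is used at most once in (a) and (b) together. The total number of cells is thus at most
\[\binom{19}{5}27^5+5036\cdot27^4+2017\cdot90\cdot27^3<2\cdot10^{11},\]
as Proposition \ref{prop_part} asserts.

\section{From partitions to congruences}\label{sec_cong}

In this section we show how a partition of the above kind gives rise to a system of congruences with no primitive solution.

\begin{prop}\label{prop_cong}
Let $e=2^k$ with $k\ge1$. Suppose that the set of primitive vectors in $\V_N$ is a disjoint union of $M$ anchored cells of weight at most $e$. Then there is a system of $a$ quadratic congruences modulo $2$ and $b$ quadratic congruences modulo $4$, in
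\[2a+4b+N-e\]
variables, all of whose solutions are even. Moreover $a+2b\le\frac12Me(k+1)+\frac12e$.
\end{prop}

\subsection{Norm forms}

For each $h\ge1$ we fix $\F_2$-bases of $\F_{2^h}$ and $\F_{2^{2h}}$. Multiplication in $\F_{2^h}$ then becomes a bilinear map
\[\mu_h:\F_2^h\times\F_2^h\to\F_2^h,\]
which vanishes only when one of its arguments does. The norm from $\F_{2^{2h}}$ to $\F_{2^h}$ becomes a map
\[\nu_h:\F_2^{2h}\to\F_2^h,\]
which vanishes only at the origin. The norm of $w$ is $w\cdot w^{2^h}$, and $w\mapsto w^{2^h}$ is $\F_2$-linear. Hence the $h$ components of $\nu_h$ are quadratic forms. We lift the coefficients of $\mu_h$ and $\nu_h$ to $\Z$ in any way.

\begin{lemma}\label{and}
Let $e=2^k$ with $k\ge0$, and let $L_1,\ldots,L_e$ be integral linear forms in a set of variables $\z$. Then one can find a set $\wbf$ of $ke$ new variables, a system of $ke/2$ quadratic congruences modulo $2$ in $(\z,\wbf)$, and a vector $\Phi$ of $e$ integral linear forms in $(\z,\wbf)$, such that every solution of the congruences has the following properties.
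\begin{enumerate}
\item[(i)] The vector $\Phi$ is primitive if and only if $L_1,\ldots,L_e$ are all odd.
\item[(ii)] If $\z$ is even then so is $\wbf$.
\end{enumerate}
\end{lemma}

We argue by induction on $k$, taking $\Phi=L_1$ when $k=0$. For $k\ge1$ put $h=e/2$. Apply the inductive hypothesis to $L_1,\ldots,L_h$ and to $L_{h+1},\ldots,L_e$, using disjoint sets of new variables. This produces vectors $\Phi'$ and $\Phi''$, each consisting of $h$ linear forms. We now let $\Phi$ be a vector of $2h$ further variables, and impose the $h$ quadratic congruences
\[\nu_h(\Phi)-\mu_h(\Phi',\Phi'')\equiv\mathbf{0}\md{2}.\]
In any solution, $\Phi$ is primitive if and only if both $\Phi'$ and $\Phi''$ are primitive, which gives (i). If $\z$ is even then so are the variables introduced earlier. Hence $\Phi'$ is even, and therefore so is $\Phi$, which gives (ii). In all we have used $2(k-1)h+2h=ke$ new variables, and half as many congruences.

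\subsection{Detecting a cell}

We can now treat the quadratic conditions as well.

\begin{lemma}\label{detect}
Let $e=2^k$, and let $C\subseteq\V_N$ be an anchored cell of weight at most $e$. Then for some $\kappa\le e/4$ one can find a set of $ke+4\kappa$ new variables, a system of $ke/2$ quadratic congruences modulo $2$ and $\kappa$ quadratic congruences modulo $4$, and a vector $\Phi_C$ of $e$ integral linear forms, all in $\x\in\Z^N$ and the new variables, such that every solution has the following properties.
\begin{enumerate}
\item[(i)] The vector $\Phi_C$ is primitive if and only if $\x$ lies in $C$ modulo $4$.
\item[(ii)] If $\x$ is even then so are all the new variables.
\end{enumerate}
\end{lemma}

Let $C$ be defined by the conditions
\[\ell_i(\x)\equiv c_i\md{2}\quad(1\le i\le\lambda),\qquad Q_j(\x)\equiv d_j\md{4}\quad(1\le j\le\kappa),\]
where $\lambda+4\kappa\le e$ and $c_1=1$. Write $t=\ell_1(\x)$. For each $j$ we introduce four new variables $\ubf_j=(u_{j1},\ldots,u_{j4})$, together with the quadratic congruence
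\begin{equation}\label{aux}
H(\ubf_j)-Q_j(\x)+d_jt^2\equiv0\md{4}.
\end{equation}
Now consider the $\lambda+4\kappa$ linear forms
\begin{equation}\label{list}
\ell_i(\x)+(1-c_i)t\quad(1\le i\le\lambda),\qquad u_{jh}+t\quad(1\le j\le\kappa,\ 1\le h\le4).
\end{equation}

We claim that, in any solution of (\ref{aux}), these forms are all odd if and only if $\x\in C$. The first of them is $t$ itself, so both statements are false if $t$ is even. Suppose then that $t$ is odd. The form $\ell_i(\x)+(1-c_i)t$ is odd precisely when $\ell_i(\x)\equiv c_i\md{2}$. The four forms $u_{jh}+t$ are all odd precisely when $\ubf_j$ is even. By (\ref{H}) and (\ref{aux}) this happens if and only if $Q_j(\x)\equiv d_j\md{4}$, and the claim follows.

If $\x$ is even then (\ref{aux}) gives $H(\ubf_j)\equiv0\md{4}$, so that each $\ubf_j$ is even. To obtain Lemma \ref{detect} we therefore extend the list (\ref{list}) to length $e$ by repeating $t$, and apply Lemma \ref{and} with $\z=(\x,\ubf_1,\ldots,\ubf_\kappa)$.

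\subsection{Proof of Proposition \ref{prop_cong}}

We apply Lemma \ref{detect} to each cell $C$ of the partition. The $N$ variables $\x$ are common to all the cells, but the new variables are distinct. To the resulting congruences we adjoin the $e/2$ quadratic congruences
\begin{equation}\label{last}
\nu_{e/2}\Big(\sum_C\Phi_C\Big)\equiv\mathbf{0}\md{2}.
\end{equation}

Consider any solution of the whole system. If $\x$ were primitive it would lie in exactly one cell. Exactly one of the vectors $\Phi_C$ would then be non-zero modulo $2$, and so their sum would be non-zero modulo $2$. This contradicts (\ref{last}). Hence $\x$ is even, and by part (ii) of Lemma \ref{detect} so are all the other variables.

It remains to count. There are $a=Mke/2+e/2$ congruences modulo $2$, and $b\le Me/4$ congruences modulo $4$. The number of variables is
\[N+Mke+4b=2a+4b+N-e,\]
and $a+2b\le\frac12Me(k+1)+\frac12e$, as required.

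\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec_pf}

By Proposition \ref{prop_part} we may apply Proposition \ref{prop_cong} with $N=513$, $k=9$ and $M<2\cdot10^{11}$. This provides integral quadratic forms $S_1,\ldots,S_a$ and $T_1,\ldots,T_b$, in $2a+4b+1$ variables, such that every solution of
\begin{equation}\label{sys}
S_i(\z)\equiv0\md{2}\quad(1\le i\le a),\qquad T_j(\z)\equiv0\md{4}\quad(1\le j\le b)
\end{equation}
is even. Put $r=a+2b$, so that $r\le2560M+256<10^{15}$. We take a second set of variables $\z'$, and let $Q_1,\ldots,Q_r$ be the forms
\[S_i(\z)+2S_i(\z')\quad(1\le i\le a),\qquad T_j(\z),\quad T_j(\z')\quad(1\le j\le b).\]
The number of variables is $2(2a+4b+1)=4r+2$.

Suppose that these forms all vanish modulo $4$. Then $\z$ satisfies (\ref{sys}), and so is even. It follows that $4\mid S_i(\z)$, and hence that $2\mid S_i(\z')$, for every $i$. Thus $\z'$ also satisfies (\ref{sys}), and it too is even. A non-trivial zero over $\Q_2$ could be scaled to have coordinates in $\Z_2$, not all even, and would then reduce to a primitive solution modulo $4$. Theorem \ref{thm1} is now proved.

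For Theorem \ref{thm2} we write $r_0$ for the number of forms just constructed. Given any $r\ge1$ we put $m=\lfloor10^{-15}r\rfloor$, so that $mr_0\le r$. We take $m$ copies of the system in Theorem \ref{thm1} and $r-mr_0$ copies of $H$, all in disjoint sets of variables. This produces $r$ integral quadratic forms in
\[m(4r_0+2)+4(r-mr_0)=4r+2m\]
variables. By Theorem \ref{thm1} and (\ref{H}) they have no primitive zero modulo $4$, and therefore no non-trivial zero over $\Q_2$.

\section{Proof of Theorem \ref{thm3}}

We start from the system used for Theorem \ref{thm2}, and set variables equal to zero until $n$ remain. This gives a system $\mathbf{Q}_0$ of $r$ integral quadratic forms in $n$ variables, with no primitive zero modulo $4$. We regard systems of $r$ quadratic forms in $n$ variables as points in an affine space of coefficients. By Bertini's theorem there is a non-zero polynomial $\Delta$ on this space, with rational coefficients, such that every system with $\Delta\ne0$ defines a smooth complete intersection of codimension $r$.

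Let $\Omega_2$ be the set of systems over $\Z_2$ which are congruent to $\mathbf{Q}_0$ modulo $4$ and have $\Delta\ne0$. This is an open set. It is non-empty, since a non-zero polynomial cannot vanish on a $2$-adic ball. No system in $\Omega_2$ has a non-trivial zero over $\Q_2$.

Next let $v$ be either the real place or an odd prime less than $(2r)^r$. Let $\Omega_v$ be the set of systems over $\Q_v$ which have a zero in $\Q_v^n$ at which the Jacobian matrix has rank $r$. Such a zero is necessarily non-trivial. The set $\Omega_v$ is open, by the implicit function theorem. It is non-empty, since it contains the system $x_1x_2,\ldots,x_1x_{r+1}$, which has the zero $(1,0,\ldots,0)$.

By weak approximation there is a system over $\Q$ which lies in $\Omega_2$ and in each of these finitely many sets $\Omega_v$. It defines a smooth complete intersection with no point over $\Q_2$, but with points over $\R$ and over $\Q_p$ for all odd $p<(2r)^r$. Since $n\ge4r+1$, Heath-Brown's result (\ref{HB}) supplies a point over $\Q_p$ for every $p\ge(2r)^r$. The variety therefore has all the properties stated in Theorem \ref{thm3}.

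\end{document}
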